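\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\JJ}{\mathcal J}
\newcommand{\VV}{\mathcal V}
\newcommand{\PP}{\mathscr P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\bh}{\boldsymbol h}
\newcommand{\bbeta}{\boldsymbol\beta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
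\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\single}{\mathsf{single}}
\newcommand{\QED}{\hfill\ensuremath{\square}}
\DeclareMathOperator{\GSE}{GSE}
\DeclareMathOperator{\tr}{tr}

\title{Ising spin glasses with an arbitrary variance profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bates and Sohn bounded the free energy of a balanced multi-species spin glass from below by that of a single-species model. For Ising spins, we prove equality at every temperature and every external field, and we allow each spin to be its own species. This follows from a variational formula for mixed $p$-spin models with an arbitrary variance profile and arbitrary external fields, which needs no balance, convexity, or symmetry. Its error is polynomial in a normalized Hilbert--Schmidt norm of the profile, and the smallness of this norm cannot be dispensed with. As an application, every regular hypergraph whose codegrees are small relative to its degree has asymptotically the Parisi free energy and ground state energy. A key step is to show that, under any external field, the one-spin term of the Parisi functional is concave in the logarithm of the path.
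\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
The free energy of the mixed $p$-spin model is given by Parisi's formula \cite{Tal06,Pan14}. In that model all interactions of a given order have the same variance. It is natural to ask whether the formula survives if one requires only that every spin receive the same \emph{total} variance.

Bates and Sohn \cite{BS} studied this question for multi-species models, and called such models \emph{balanced}. Their main theorem, which extends an inequality of Issa \cite{Issa}, says that the single-species free energy is a lower bound. It holds for Ising and spherical spins, with or without an external field. Equality has since been proved for Ising spins without a field by Chen, Issa, and Mourrat \cite{CIM} (see also Ho \cite{Ho}), and for spherical spins by Chen and Mourrat \cite{CM}. These results leave two difficulties.

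\begin{enumerate}
\item \emph{External fields.} The Ising proofs use a convexity property of the one-spin free energy that fails in a strong field \cite[Section~6]{Mou21}. Boursier and Mourrat \cite{BoM} identified the limit with fields by constraining the magnetizations, and Chen, Ho, and Issa \cite{CHI} treated general vector spins. To our knowledge, their formulas have not been reduced to a single species in the balanced case.

\item \emph{The number of species.} All of these works concern a fixed number of large classes of exchangeable spins. Less is known without this structure. Franz and Toninelli \cite{FT} treated the Kac limit under a positivity condition, and Hachem \cite{Hac} treated general two-spin variance profiles at high temperature. Very recently, the free energy and ground state energy of the Edwards--Anderson model on $(\Z_\ell)^D$ were shown to converge to their Sherrington--Kirkpatrick values as $D\to\infty$, with or without a field. See \cite{EA}, which gives a quantitative comparison at zero field and attributes the convergence to its reference~[2].
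\end{enumerate}

This paper removes both restrictions for Ising spins.
\begin{itemize}
\item Theorem~\ref{thm_bal} turns the Bates--Sohn inequality into an equality for every external field, with a polynomial error bound. The interactions may be supported on any hypergraph with small codegrees.
\item Theorem~\ref{thm_main} drops the balance assumption as well. It gives the free energy, at all temperatures, for an arbitrary mean-field variance profile and arbitrary site-dependent fields.
\item Corollary~\ref{cor_sharp} shows that our mean-field hypothesis is necessary for two-spin models at high temperature.
\end{itemize}

\subsection{Spin glasses with a variance profile}
Fix an integer $P\ge2$. A \emph{variance profile} assigns a number $v_e\ge0$ to every set $e\subseteq\{1,\dots,N\}$ with $1\le|e|\le P$. For $x\in\R^N$ write $x_e=\prod_{i\in e}x_i$. Given $\bh\in\R^N$ and independent standard normal variables $(g_e)$, define
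\[
H(\sigma)=\sum_e\sqrt{v_e}\,g_e\sigma_e+\sum_{i=1}^Nh_i\sigma_i,\qquad\sigma\in\{-1,1\}^N.
\]
The profile is encoded by the multilinear polynomial
\[
\xi(x)=\sum_ev_ex_e,
\]
and $H(\sigma),H(\sigma')$ have covariance $\xi(\sigma\sigma')$. Here and below, products of vectors are coordinatewise, and $\cdot$ is the inner product. The free energy and ground state energy are
\[
F(\xi,\bh)=\frac1N\E\log\Big(2^{-N}\sum_\sigma\e^{H(\sigma)}\Big),\qquad
\GSE(\xi,\bh)=\frac1N\E\max_\sigma H(\sigma).
\]
We make two assumptions, with parameters $L\ge1$ and $\eps>0$. The first bounds the variance received by each spin:
\begin{equation}\tag{H1}\label{H1}
\partial_i\xi(\one)=\sum_{e\ni i}v_e\le L\quad\text{for every $i$.}
\end{equation}
The second says that this variance is spread over many other spins:
\begin{equation}\tag{H2}\label{H2}
\frac1N\sum_{i\ne j}\Big(\sum_{e\ni i,j}v_e\Big)^2=\frac1N\big\|\nabla^2\xi(\one)\big\|_{\mathrm{HS}}^2\le\eps.
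\end{equation}
This is the analogue for variances of the mean-field condition of Basak and Mukherjee \cite{BaM}. A model with a fixed number of species has $\eps=O(1/N)$, and a $d$-regular graph has $\eps=O(1/d)$.

Given $\bbeta=(\beta_p)_{p\ge1}$ and $h\in\R$, the \emph{single-species model} has external field $h$ at each site and covariance $N\xi^\single(\sigma\cdot\sigma'/N)$, where $\xi^\single(x)=\sum_p\beta_p^2x^p$. Let $\PP(\bbeta,h)$ and $\mathscr E(\bbeta,h)$ be its limiting free energy and ground state energy. The former is the value of Parisi's formula.

\subsection{Main results}

\begin{definition}
Let $\bbeta=(\beta_1,\dots,\beta_P)$ satisfy $\sum_pp\beta_p^2\le L$. A profile is \emph{$\eps$-balanced} with parameter $\bbeta$ if
\begin{equation}\tag{H3}\label{H3}
\frac1N\sum_{i=1}^N\sum_{p=1}^P\big|d_{p,i}-p\beta_p^2\big|\le\eps,\qquad\text{where}\quad d_{p,i}=\sum_{e\ni i,\ |e|=p}v_e .
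\end{equation}
\end{definition}

Throughout the paper, $C$ denotes a constant that depends only on $P$ and $L$ and may change from line to line. We also set $c=10^{-5}P^{-2}$.

\begin{theorem}[Equality for balanced profiles]\label{thm_bal}
Assume \eqref{H1}, \eqref{H2}, \eqref{H3}. For every $h\in\R$,
\[
\big|F(\xi,h\one)-\PP(\bbeta,h)\big|\le C\eps^c.
\]
Moreover, $\GSE(\xi,h\one)\to\mathscr E(\bbeta,h)$ along any sequence of such profiles with $P,L,\bbeta,h$ fixed and $\eps\to0$.
\end{theorem}

The general formula requires some notation. A \emph{path} is a nondecreasing, right-continuous function $q\colon[0,1)\to[0,\infty)$ with finitely many values. Given a path $q$ and $S\ge\max q$, let $m(t)$ be the Lebesgue measure of $\{u:q(u)\le t\}$, and solve the Parisi equation
\begin{equation}\label{pde}
\partial_t\Phi+\tfrac12\big(\partial_x^2\Phi+m(t)(\partial_x\Phi)^2-1\big)=0,\qquad\Phi(S,x)=\log\cosh x.
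\end{equation}
The one-spin free energy is $\phi_h(q)=\Phi(0,h)-\log\cosh h$. It does not depend on $S$. For a path $a$ and a vector $\boldsymbol b\in[0,\infty)^N$, define
\begin{align*}
A_h(a)&=\sup_{\text{paths }q}\Big\{2\phi_h(q)+\int_0^1a(u)\Big(1+\log\frac{q(u)}{a(u)}\Big)\dd u\Big\},\\
B_\xi(\boldsymbol b)&=\sup_{x\in[0,1]^N}\Big\{\sum_{i=1}^Nb_i\log x_i-\xi(x)\Big\}.
\end{align*}
A logarithm with coefficient zero is read as zero. For a vector of paths $\ba=(a_1,\dots,a_N)$, let
\[
\JJ(\ba)=\sum_{i=1}^NA_{h_i}(a_i)+\int_0^1B_\xi(\ba(u))\,\dd u .
\]
Let $\JJ^*$ be the infimum of $\JJ$ over vectors of paths with values in $[0,L]$, and set
\begin{equation}\label{Vdef}
\VV(\xi,\bh)=\frac1N\sum_{i=1}^N\log\cosh h_i+\frac{\xi(\one)+\JJ^*}{2N}.
\end{equation}

\begin{theorem}[Free energy of an arbitrary profile]\label{thm_main}
Assume \eqref{H1} and \eqref{H2}. For every $\bh\in\R^N$,
\[
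\big|F(\xi,\bh)-\VV(\xi,\bh)\big|\le C\eps^c.
\]
\end{theorem}

The formula is built on logarithmic coordinates. Since $\xi$ has nonnegative coefficients, it is convex in $\log x$, even when it is not convex in $x$. Proposition~\ref{prop_concave} shows that $\phi_h$ is concave in $\log q$, even when it is not concave in $q$. Both suprema above are therefore concave problems.

\begin{remark}[Origin of the ideas]
The architecture of the proof follows \cite{CIM}. One bound comes from Mourrat's argument at contact points \cite{Mou21}. The other comes from a version of the Aizenman--Sims--Starr scheme \cite{ASS}, combined with a concavity property of $\phi_h$. We prove that property through the sign pattern of a Hessian, as in \cite{CIM}, using monotonicity statements of the type found in \cite{Pan05,AC16}.

As in \cite{AL,BoM}, we work with one branch of the cascade and avoid ultrametricity. The concentration estimates of \cite{BoM,CHI} use permutation symmetry, which is not available here. We replace it by an argument in the spirit of Ghirlanda and Guerra \cite{GG}, made uniform over a small net. Nets of gradients come from the theory of nonlinear large deviations \cite{CD,Eld}; see \cite{BG} for related bounds on hypergraphs.
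\QED
\end{remark}

\begin{remark}[Limitations]
We treat only Ising spins. For the spherical half of the theorem in \cite{BS}, we add nothing to \cite{CM}. The exponent $c$ is surely far from optimal; Corollary~\ref{cor_sharp} shows only that it cannot exceed $1$. We claim no polynomial rate for the ground state energy.
\QED
\end{remark}

\section{Applications}\label{sec_apps}

The results of this section are proved in Section~\ref{sec_app_proofs}.

\subsection{Multi-species models with an external field}
Assign to each site $i$ a species $s(i)$ from a fixed finite set $\mathscr S$, so that the proportion of species $s$ tends to $\lambda_s>0$ as $N\to\infty$. Given symmetric arrays $(\Delta_{s_1,\dots,s_p})$, consider
\[
H_N(\sigma)=\sum_{p\ge1}N^{-(p-1)/2}\sum_{i_1,\dots,i_p}\Delta_{s(i_1),\dots,s(i_p)}\,g_{i_1,\dots,i_p}\sigma_{i_1}\cdots\sigma_{i_p}+h\sum_i\sigma_i .
\]
The hypotheses of \cite{BS} are that
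\begin{equation}\label{BSbal}
\sum_{s_2,\dots,s_p}\Delta^2_{s,s_2,\dots,s_p}\lambda_{s_2}\cdots\lambda_{s_p}=\beta_p^2\quad\text{for all $s\in\mathscr S$ and $p\ge1$,}
\end{equation}
and that $\sum_pR^p\beta_p^2<\infty$ for some $R>1$.

\begin{corollary}[Equality in the Bates--Sohn bound]\label{cor_BS}
Under these hypotheses, for every $h\in\R$, the free energy and ground state energy of $H_N$ on $\{-1,1\}^N$ converge to $\PP(\bbeta,h)$ and $\mathscr E(\bbeta,h)$.
\end{corollary}

The case $h=0$ is the result of \cite{CIM,Ho} mentioned above.

\subsection{Regular hypergraphs}
The \emph{codegree} of two distinct vertices in a hypergraph is the number of edges that contain both.

\begin{corollary}[Universality over hypergraphs]\label{cor_hyper}
Fix $p\ge2$, $\beta>0$, $h\in\R$, and let $\bbeta$ have $\beta_p=\beta$ as its only nonzero entry. Let $G$ be any $p$-uniform, $d$-regular hypergraph whose codegrees are at most $d'$. Consider
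\[
H(\sigma)=\beta\sqrt{p/d}\sum_{e\in G}J_e\sigma_e+h\sum_i\sigma_i,
\]
where the $J_e$ are independent standard normal variables or independent uniform signs. The free energy is $\PP(\bbeta,h)+O((d'/d)^c)$, with $c=10^{-5}p^{-2}$ and an implied constant depending only on $p$ and $\beta$. The ground state energy tends to $\mathscr E(\bbeta,h)$ as $d'/d\to0$.
\end{corollary}

For example, impose a parity constraint with a random right-hand side on each edge of $G$. The largest satisfiable fraction of the constraints then has expectation
\[
\frac12+\Big(\frac{\mathscr E_p}2+o(1)\Big)\sqrt{\frac pd}\qquad\text{as $d'/d\to0$,}
\]
where $\mathscr E_p$ is the ground state energy for $\xi^\single(x)=x^p$ and $h=0$. Asymptotics of this type are known for \emph{random} graphs and hypergraphs \cite{DMS,Sen}; here $G$ is arbitrary. Another example is the $\pm1$ gauge glass on a $D$-dimensional torus of side at least $3$. Its spins sit on bonds and interact around plaquettes, so $p=4$, $d=2(D-1)$, and $d'=1$.

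\begin{remark}[The Edwards--Anderson model]
The case $p=2$ includes the Edwards--Anderson model in high dimension, where convergence is already known \cite{EA}. We have not compared our argument with the proofs of that result, and we claim no priority for two-spin models on regular graphs.
\QED
\end{remark}

\subsection{Necessity of the mean-field condition}

\begin{corollary}[A necessary and sufficient condition]\label{cor_sharp}
Let $S_N$ be symmetric, doubly stochastic $N\times N$ matrices with zero diagonal. Let $\xi_N(x)=\beta^2\,x\cdot S_Nx$ and $\bbeta=(0,\beta)$. The following are equivalent.
\begin{enumerate}
\item[\textup{(a)}] $N^{-1}\tr S_N^2\to0$.
\item[\textup{(b)}] $F(\xi_N,h\one)\to\PP(\bbeta,h)$ for every $\beta>0$ and $h\in\R$.
\item[\textup{(c)}] $F(\xi_N,0)\to\PP(\bbeta,0)$ for some $\beta\in(0,1/\sqrt2)$.
\end{enumerate}
For $\beta<1/\sqrt2$ we have $\PP(\bbeta,0)-F(\xi_N,0)\ge c_0\beta^4N^{-1}\tr S_N^2$, with $c_0>0$ absolute.
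\end{corollary}

\section{Proof of main results}

\subsection{Logarithmic concavity of the one-spin free energy}
We first recall some standard facts; see \cite{AC15} and \cite[Section~2]{CIM}. On each interval where $m$ is constant, \eqref{pde} is solved by the Cole--Hopf formula. The solution is even and convex in $x$, and its $x$-derivatives of all positive orders are bounded. Let $Z$ solve $\dd Z_t=m(t)\partial_x\Phi(t,Z_t)\dd t+\dd W_t$ with $Z_0=h$, where $W$ is a Brownian motion. Then
\[
T_h(q)(u)=\E\big[\partial_x\Phi(q(u),Z_{q(u)})^2\big]
\]
is a path with values in $[0,1]$. Suppose that $q=q_k$ on $[m_k,m_{k+1})$, where $0=m_0<\dots<m_{n+1}=1$, and let $T_k$ be the value of $T_h(q)$ on this interval. Both $\phi_h$ and $T_k$ are continuous on the cone $0\le q_0\le\dots\le q_n$ and smooth in its interior, and
\begin{equation}\label{dphi}
\partial_{q_k}\phi_h=-\tfrac12(m_{k+1}-m_k)T_k .
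\end{equation}
In particular, $\phi_h$ is nonincreasing and $\frac12$-Lipschitz in $L^1$, with $\phi_h(0)=0$.

\begin{proposition}[Logarithmic concavity]\label{prop_concave}
For every $h\in\R$, the function $\phi_h$ is concave in $(\log q_0,\dots,\log q_n)$. Consequently, for every path $r$, with $T=T_h(r)$,
\begin{equation}\label{Aexact}
A_h(rT)=2\phi_h(r)+\int_0^1rT(1-\log T)\,\dd u .
\end{equation}
\end{proposition}

\begin{proof}
By symmetry we may assume $h\ge0$. We use the maximum principle in the following form. Suppose $w$ has at most linear growth and satisfies
\[
w_t+\tfrac12w_{xx}+bw_x+b'w\le0\quad\text{for $x>0$, off finitely many times,}
\]
where $b$ is bounded above and $b'$ is bounded. If $w\ge0$ at the terminal time and at $x=0$, then $w\ge0$ for all $x\ge0$. (To see this, add a small multiple of $\e^{-C't}(1+x^2)$ with $C'$ large.)

Let $m\ge0$ be any step function on $[0,S]$, let $\lambda>0$, and let $t_1\le S$. Put $\mathcal L=\partial_t+\frac12\partial_x^2+mf\partial_x$, and define $f$ and $\chi$ by
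\[
\mathcal Lf=0,\quad f(S,x)=\tanh(\lambda x),\qquad\qquad\mathcal L\chi=0,\quad\chi(t_1,x)=f(t_1,x)^2 .
\]
Then $f$ is odd and nondecreasing in $x$, while $\chi$ is even and nonnegative. We claim that for $x\ge0$:
\begin{enumerate}
\item[(i)] $xf_x\le f$ and $\chi_x\ge0$;
\item[(ii)] $\chi$ is nondecreasing in $m$ and in $\lambda$;
\item[(iii)] $x\chi_x\le2\chi$.
\end{enumerate}

For (i), the functions $w=-f_{xx}$ and $w=\chi_x$ solve $\mathcal Lw+3mf_xw=0$ and $\mathcal Lw+mf_xw=0$, respectively. Both vanish at $x=0$ and have nonnegative terminal values, so both are nonnegative. Concavity of $f$ on $[0,\infty)$ gives $xf_x\le f$.

For (ii), let $\tilde m\ge m$ and $\tilde\lambda\ge\lambda$. Then $w=\tilde f-f$ satisfies
\[
\tilde{\mathcal L}w+\tilde mf_xw=-(\tilde m-m)ff_x\le0,
\]
so $\tilde f\ge f\ge0$ for $x\ge0$. By (i) and parity, $\tilde{\mathcal L}(\tilde\chi-\chi)=-(\tilde m\tilde f-mf)\chi_x\le0$ on the whole line. The terminal value of $\tilde\chi-\chi$ is nonnegative, so $\tilde\chi\ge\chi$.

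For (iii), let $w=2\chi-x\chi_x$. We have $\mathcal L(x\chi_x)=\chi_{xx}+m(f-xf_x)\chi_x$ and $w_x=\chi_x-x\chi_{xx}$. Hence, by (i),
\[
\mathcal Lw-\frac{w_x}x=-\frac{\chi_x}x-m(f-xf_x)\chi_x\le0 .
\]
Also $w(t,0)\ge0$ and $w(t_1,\cdot)=2f(f-xf_x)\ge0$. The drift $mf-1/x$ is bounded above, so (iii) follows.

Now let $0<q_0<\dots<q_n$. With $S=q_n$, $\lambda=1$, and $t_1=q_k$, we have $T_k(q;h)=\chi(0,h)$. Increasing $q_l$ for some $l<k$ decreases $m$, so (ii) gives
\begin{equation}\label{offdiag}
\partial_{q_l}T_k\le0\qquad(l<k).
\end{equation}
Next let $\lambda\ge1$. The change of variables $(t,x)\mapsto(\lambda^2t,\lambda x)$ identifies $T_k(\lambda^2q;\lambda h)$ with $\chi(0,h)$ for the parameters $(\lambda m,\lambda)$. By (iii), $T_k(\lambda^2q;x)/x^2$ is nonincreasing in $x>0$. Therefore
\[
T_k(q;h)\overset{\text{(ii)}}\le T_k(\lambda^2q;\lambda h)\overset{\text{(iii)}}\le\lambda^2T_k(\lambda^2q;h).
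\]
Differentiating at $\lambda=1$ yields
\begin{equation}\label{rowsum}
T_k+\sum_lq_l\,\partial_{q_l}T_k\ge0 .
\end{equation}
By \eqref{dphi}, the Hessian of $-2\phi_h$ in the variables $\log q_k$ has entries
\[
(m_{k+1}-m_k)\,q_k\big(q_l\,\partial_{q_l}T_k+\one_{\{k=l\}}T_k\big).
\]
This matrix is symmetric. Its off-diagonal entries are nonpositive by \eqref{offdiag}, and its row sums are nonnegative by \eqref{rowsum}. It is thus positive semidefinite.

Finally, write two paths $q,r$ on a common partition. The tangent inequality at $r$ reads
\[
2\phi_h(q)+\int_0^1rT\log q\le2\phi_h(r)+\int_0^1rT\log r,
\]
and it extends to the boundary of the cone by continuity. This proves \eqref{Aexact}.
\end{proof}

Taking $q=a$ shows $A_h(a)\ge0$, and taking $x=\one$ shows $B_\xi\ge-\xi(\one)$. Since $\JJ(0)=0$, we have
\begin{equation}\label{Jrange}
-LN\le-\xi(\one)\le\JJ^*\le0 .
\end{equation}
Together with Jensen's inequality, this shows that $F$ and $\VV$ both lie in an interval of length $L/2$ starting at $N^{-1}\sum_i\log\cosh h_i$. So we may assume that $\eps$ is small in terms of $P$ and $L$. For the rest of the proof, set
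\begin{equation}\label{params}
K=\big\lfloor\eps^{-1/(63(P+1))}\big\rfloor,\qquad\delta=\frac1{K+1},\qquad m_k=k\delta,\qquad\eta=K^{-6}.
\end{equation}
Thus $K$ is large, and it suffices to prove Theorem~\ref{thm_main} with error $CK^{-1/(200P)}$.

\subsection{The enriched model}
Let $\omega_1,\dots,\omega_{K+1}$ be independent random elements, and let $\FF_k$ be generated by the first $k$ of them. Given a random variable $U$ with all exponential moments, define
\[
X_{K+1}=U,\qquad X_{k-1}=\frac1{m_k}\log\E\big[\e^{m_kX_k}\mid\FF_{k-1}\big],\qquad X(U)=X_0 .
\]
Let $\Q$ be the probability measure with density
\begin{equation}\label{density}
\exp\sum_{k=1}^{K+1}m_k(X_k-X_{k-1})=\exp\Big(U-\delta\sum_{k=0}^KX_k\Big),
\end{equation}
and denote its expectation by $\la\cdot\ra$. For $1\le k\le K$, let $\la\cdot\ra_k$ denote expectation over two replicas that have law $\Q$, share $\omega_1,\dots,\omega_k$, and are conditionally independent given $\FF_k$. A prime marks the second replica.

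If $U$ depends on a parameter, then $\partial X_k=\la\partial U\mid\FF_k\ra$ by induction. Suppose that $z$ is a standard normal coordinate of $\omega_l$, with $l\le K$, and that $z$ and $y$ enter $U$ only through a term $\sqrt y\,zf-\frac y2f^2$. Here $f$ is bounded and does not involve $z$. Gaussian integration by parts against \eqref{density} gives
\begin{equation}\label{ibp}
\la wz\ra=\sqrt y\,\Big\la w\Big(f-\delta\sum_{k=l}^K\la f\mid\FF_k\ra\Big)\Big\ra
\end{equation}
for every bounded $w$ that does not involve $z$. The choice $w=f$ yields
\begin{equation}\label{dvar}
\partial_yX=-\frac\delta2\sum_{k=l}^K\la ff'\ra_k\le0 .
\end{equation}

\begin{lemma}[Change of Hamiltonian]\label{lem_change}
Let $W$ have all exponential moments. With brackets referring to $U$,
\begin{equation}\label{jensen}
X(U+W)-X(U)\ge\delta^{-1}\log\la\e^{\delta W}\ra\ge\la W\ra .
\end{equation}
The density $\mathcal D$ of the $k$-th two-replica law for $U+W$, relative to that for $U$, satisfies
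\begin{equation}\label{densbound}
\la\mathcal D^{\pm2}\ra_k\le\la\e^{8|W|}\ra,\qquad\la|\mathcal D-1|\ra_k\le8\log\la\e^{|W|}\ra .
\end{equation}
\end{lemma}

\begin{proof}
The differences $Y_j=X_j(U+W)-X_j(U)$ obey the same recursion under $\Q$, starting from $Y_{K+1}=W$. Since $\delta\le m_j\le1$, Jensen's inequality gives
\[
\la W\mid\FF_j\ra\le\delta^{-1}\log\la\e^{\delta W}\mid\FF_j\ra\le Y_j\le\log\la\e^W\mid\FF_j\ra .
\]
This proves \eqref{jensen}, and also $|Y_j|\le\log\la\e^{|W|}\mid\FF_j\ra$. Next,
\[
\log\mathcal D=W+W'-\delta\sum_{j=0}^KY_j-\delta\sum_{j=k+1}^KY_j'-m_{k+1}Y_k .
\]
The absolute values of the coefficients sum to $4$. By convexity, $\la\e^{2|\log\mathcal D|}\ra_k\le\la\e^{8|W|}\ra$ and $\la|\log\mathcal D|\ra_k\le4\log\la\e^{|W|}\ra$. Finally, $\la|\mathcal D-1|\ra_k=2\la(1-\mathcal D)_+\ra_k\le2\la|\log\mathcal D|\ra_k$.
\end{proof}

We apply this construction with
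\[
\omega_1=(\tau,g,z^1),\qquad\omega_k=z^k\quad(2\le k\le K),\qquad\omega_{K+1}=\sigma .
\]
The $z^k$ are standard normal vectors in $\R^N$, and the $\tau_i$ are i.i.d.\ Bernoulli variables. The $\sigma_i$ are independent and equal $\pm1$ with probability $\e^{\pm h_i}/(2\cosh h_i)$. Put $s=\tau\sigma$. For variances $\tilde v_e\ge0$ and $y_i^l\ge0$, let
\begin{equation}\label{Udef}
U=\sum_e\Big(\sqrt{\tilde v_e}\,g_es_e-\frac{\tilde v_e}2s_e^2\Big)+\sum_{i=1}^N\sum_{l=1}^K\Big(\sqrt{y_i^l}\,z_i^ls_i-\frac{y_i^l}2s_i^2\Big).
\end{equation}
Superscripts $j,k,l$ index levels. We write
\[
q_i^k=\sum_{l\le k}y_i^l,\qquad M^k=\la s\mid\FF_k\ra,\qquad x=ss',\qquad\bar x^k=\la x\ra_k=\la(M^k)^2\ra .
\]
Since $(M^k)$ is a martingale, $0\le\bar x_i^1\le\dots\le\bar x_i^K\le1$. By \eqref{dvar},
\begin{equation}\label{dy}
\frac{\partial X}{\partial y_i^l}=-\frac\delta2\sum_{k\ge l}\bar x_i^k\in[-\tfrac12,0].
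\end{equation}
We identify a nondecreasing sequence $(q^k)_{k=1}^K$ with the path that equals $0$ on $[0,\delta)$ and $q^k$ on $[m_k,m_{k+1})$. If $\tau=\one$ and $\tilde v=0$, the recursion splits over sites, and the Cole--Hopf formula gives $X=\sum_i\phi_{h_i}(q_i)$.

Let $X^*$ be the value of $X$ when $\tau=\one$, $\tilde v=v$, and $y=0$. The logarithm of the partition function is a $\sqrt{\xi(\one)}$-Lipschitz function of $g$. So Jensen's inequality and Gaussian concentration give
\begin{equation}\label{XvsF}
0\le X^*+\frac{\xi(\one)}2+\sum_i\log\cosh h_i-NF(\xi,\bh)\le\frac{\delta\xi(\one)}2 .
\end{equation}
Our goal is therefore to show that $|2X^*-\JJ^*|\le CNK^{-1/(200P)}$.

\subsection{Concentration of local overlaps}
The coordinates of $x$ do not concentrate, but we will show that those of $\nabla\xi(x)$ do, on average. Let $\xi_p$ be the part of $\xi$ of degree $p$. For a finite symmetric set $\GG\subset[-1,1]^N$, define the seminorm $\|z\|_\GG=\max_{w\in\GG}w\cdot z$. Note that $\|z\|_\GG\le\|z\|_1$.

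\begin{lemma}[A small net]\label{lem_net}
For each $p$ there is a symmetric set $\GG\subset[-1,1]^N$ with $\log\#\GG\le K^{-62}N$ such that
\[
\|\nabla\xi_p(x)-\nabla\xi_p(\tilde x)\|_1\le C\|x-\tilde x\|_\GG+CN/K\qquad\text{for all }x,\tilde x\in[-1,1]^N .
\]
\end{lemma}

\begin{proof}
Let $\kappa=K^{-63}$, so that $\eps\le\kappa^{P+1}$. For $x,b\in[-1,1]^N$, the vector $w(x,b)=\nabla^2\xi_p(x)b$ has entries
\[
w_i(x,b)=\sum_{e\ni i,\ |e|=p}v_e\sum_{j\in e\setminus\{i\}}b_j\,x_{e\setminus\{i,j\}}\in[-PL,PL].
\]
Independently for each $j$, let $\hat x_j=\operatorname{sgn}(x_j)/\kappa$ with probability $\kappa|x_j|$, and $\hat x_j=0$ otherwise. Define $\hat b$ in the same way, independently of $\hat x$. Then $\E w(\hat x,\hat b)=w(x,b)$. In $w_i(\hat x,\hat b)$, each inner sum has second moment at most $P^2\kappa^{1-P}$. The inner sums for $e$ and $e'$ are independent unless $e$ and $e'$ share a site other than $i$. By \eqref{H2},
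\[
\sum_i\operatorname{Var}w_i(\hat x,\hat b)\le P^2\kappa^{1-P}\sum_{i\ne j}\Big(\sum_{e\ni i,j}v_e\Big)^2\le P^2\kappa^2N .
\]
By Markov's inequality, some realization of $(\hat x,\hat b)$ has at most $6\kappa N$ nonzero entries and satisfies $\|w(\hat x,\hat b)-w(x,b)\|_1\le3P\kappa N$.

The number of points of $\{0,\pm1/\kappa\}^{2N}$ with at most $6\kappa N$ nonzero entries is at most $\kappa^{-6\kappa N}(1+2\kappa)^{2N}\le\exp(K^{-62}N)$. For each such point, truncate the entries of $w(\hat x,\hat b)/(PL)$ to $[-1,1]$, and let $\GG$ be the resulting set. It is symmetric because $w$ is odd in $b$. To conclude, let $b$ be the vector of signs of $\nabla\xi_p(x)-\nabla\xi_p(\tilde x)$, and write
\[
\|\nabla\xi_p(x)-\nabla\xi_p(\tilde x)\|_1=\int_0^1(x-\tilde x)\cdot w\big(\lambda x+(1-\lambda)\tilde x,b\big)\,\dd\lambda\le PL\|x-\tilde x\|_\GG+6P\kappa N .\qedhere
\]
\end{proof}

The next result holds for any variances $\tilde v$ and any Bernoulli parameter.

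\begin{proposition}[Concentration at a maximizer]\label{prop_conc}
Let $\Pi(y)$ be the sum of a linear function and
\[
\sum_{i,k}\big(b_i^k\log q_i^k+c_i^k\log y_i^k\big),\qquad\text{where }b_i^k,c_i^k\ge0\text{ and }\max_i\sum_k(b_i^k+c_i^k)\le L+1 .
\]
Suppose that $y$ maximizes $X+\Pi$ over $(0,\infty)^{NK}$ and that $K^{-14}\le y_i^l\le K^{14}$ for all $i,l$. Then for every $p$,
\begin{equation}\label{conc}
\delta\sum_{k=1}^K\Big(\big\la\|\nabla\xi_p(x)-\nabla\xi_p(\bar x^k)\|_1\big\ra_k+\big|\la\xi_p(x)\ra_k-\xi_p(\bar x^k)\big|\Big)\le CNK^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
By Euler's identity,
\[
\la\xi_p(x)\ra_k-\xi_p(\bar x^k)=p^{-1}\big\la x\cdot(\nabla\xi_p(x)-\nabla\xi_p(\bar x^k))\big\ra_k .
\]
So with $\GG$ as in Lemma~\ref{lem_net}, it suffices to prove
\begin{equation}\label{concG}
\delta\sum_{k=1}^K\big\la\|x-\bar x^k\|_\GG\big\ra_k\le CNK^{-1/2}.
\end{equation}
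The term $k=K$ contributes at most $2\delta N$. For $k<K$, we use the decomposition
\begin{equation}\label{decomp}
x-\bar x^k=\big((M^k)^2-\bar x^k\big)+s'(s-M^k)+M^k(s'-M^k).
\end{equation}
Let $d_k=\|\bar x^{k+1}-\bar x^k\|_1=\la\|M^{k+1}-M^k\|_2^2\ra$, and note that $\sum_{k<K}d_k\le N$.

\medskip\noindent\emph{Step 1: the first term of \eqref{decomp}.}
Let $\Xi_i^l=z_i^ls_i/\sqrt{y_i^l}-s_i^2$, and let $\Xi^{K+1}=0$. By \eqref{ibp},
\begin{equation}\label{Xi}
\la\Xi^l\mid\FF_{l-1}\ra=-\delta\sum_{j=l}^K\big\la(M^j)^2\mid\FF_{l-1}\big\ra .
\end{equation}
In particular $\la\Xi_i^l\ra=2\,\partial X/\partial y_i^l\le0$. Fix $l$ and $w\in[-\frac14,\frac14]^N$, and obtain $\tilde y$ from $y$ by multiplying each $y_i^l$ by $(1+w_i)^2$. Each argument of a logarithm in $\Pi$ changes by a relative amount at most $|2w_i+w_i^2|\le\frac9{16}$. Hence $\Pi(\tilde y)\ge\Pi(y)+\nabla\Pi(y)\cdot(\tilde y-y)-C\|w\|_2^2$. Since $y$ is a maximizer, $\nabla\Pi(y)=-\nabla X(y)$ and
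\[
X(\tilde y)-X(y)\le\nabla X(y)\cdot(\tilde y-y)+C\|w\|_2^2\le\sum_iy_i^lw_i\la\Xi_i^l\ra+C\|w\|_2^2 .
\]
The change in the Hamiltonian is $W=\sum_iy_i^l(w_i\Xi_i^l-\frac12w_i^2s_i^2)$. So \eqref{jensen} gives
\[
\log\Big\la\exp\Big(\delta\sum_iy_i^lw_i\big(\Xi_i^l-\la\Xi_i^l\ra\big)\Big)\Big\ra\le C\delta K^{14}\|w\|_2^2 .
\]
Take $w_i=K^{-45}b_i/y_i^l$ with $b\in\GG$, so that $|w_i|\le K^{-31}$. Summing the exponential moments over $\GG$ and applying Jensen's inequality, we get
\[
\big\la\|\Xi^l-\la\Xi^l\ra\|_\GG\big\ra\le\frac{K^{-62}N(1+C\delta K^{14})}{\delta K^{-45}}\le CNK^{-3}.
\]
By \eqref{Xi}, $\la(M^{k+1})^2\mid\FF_k\ra=\delta^{-1}\la\Xi^{k+2}-\Xi^{k+1}\mid\FF_k\ra$. This vector dominates $(M^k)^2$ coordinatewise, and the difference has expected $\ell^1$ norm $d_k$. Consequently
\begin{equation}\label{step1}
\big\la\|(M^k)^2-\bar x^k\|_\GG\big\ra\le CNK^{-2}+2d_k .
\end{equation}

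\medskip\noindent\emph{Step 2: the other two terms.}
Let $k<l\le K$. Given $\FF_{l-1}$, the vector $z^l$ has a $\Q$-density $\e^{-V}$, where $V(z)=\frac12\|z\|_2^2-m_lX_l+\text{const}$. Its gradient is $\zeta^l=z^l-m_l\sqrt{y^l}\,M^l$. Since $X_l$ is convex in $z^l$, we have $V(z-w)\le V(z)-w\cdot\nabla V(z)+\frac12\|w\|_2^2$. Integrating $\e^{-V(z-w)}$ in $z$ shows that
\begin{equation}\label{subg}
\big\la\e^{w\cdot\zeta^l}\mid\FF_{l-1}\big\ra\le\e^{\|w\|_2^2/2}\qquad\text{for all }w\in\R^N.
\end{equation}
Now fix the values of $\omega_1,\dots,\omega_k$, and fix $b\in[-1,1]^N$. Choose $w=w(\sigma)\in\{b\tilde w:\tilde w\in\GG\}$ such that $w\cdot(s-M^k)=\|b(s-M^k)\|_\GG$. Define
\[
\Gamma^l=s-\delta\sum_{j=l}^KM^j-m_lM^l=\sum_{j=l+1}^{K+1}m_j(M^j-M^{j-1}),\qquad\Gamma^{K+1}=0 .
\]
The vector $w$ does not involve $z^l$, so \eqref{ibp} applies. Together with \eqref{subg} and the sub-Gaussian maximal inequality, it gives
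\[
\big|\la w\cdot\Gamma^l\mid\FF_k\ra\big|=\Big|\Big\la\sum_i\frac{w_i\zeta_i^l}{\sqrt{y_i^l}}\ \Big|\ \FF_k\Big\ra\Big|\le\sqrt{2K^{14}N\log\#\GG}\le2NK^{-24}.
\]
We have $s-M^{k+1}=\sum_{j=k+2}^{K+1}(\Gamma^{j-1}-\Gamma^j)/m_j$. After regrouping, the absolute values of the coefficients of the $\Gamma^l$ sum to at most $2/m_{k+2}\le K+1$. Therefore
\[
\big\la\|b(s-M^k)\|_\GG\mid\FF_k\big\ra\le CN/K+\big\la\|M^{k+1}-M^k\|_1\mid\FF_k\big\ra .
\]
This holds for every $b$ and every value of $\omega_1,\dots,\omega_k$. By conditional independence, it applies with $b=s'$. It also applies with $b=M^k$ and the replicas exchanged. Combining these bounds with \eqref{step1}, we obtain
\[
\big\la\|x-\bar x^k\|_\GG\big\ra_k\le CN/K+2d_k+2\sqrt{Nd_k}.
\]
Summing over $k$ and using Cauchy--Schwarz proves \eqref{concG}.
\end{proof}

In the next two subsections we differentiate a function of the form $\Psi(t)=\max_yG(t,y)$. In both cases the maximizers lie in a compact set independent of $t$, on which $G$ is uniformly Lipschitz in $t$. So $\Psi$ is Lipschitz, and for almost every $t$ we have $\Psi'(t)=\partial_tG(t,y)$ at any maximizer $y$.

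\subsection{Free energy upper bound}

\begin{proposition}\label{prop_upper}
We have $2X^*\le\JJ^*+CNK^{-1/2}$.
\end{proposition}

\begin{proof}
Fix paths $a_1,\dots,a_N$ with values in $[0,L]$, and let $a_i^k$ be the average of $a_i$ over $[m_k,m_{k+1})$. In \eqref{Udef} take $\tau=\one$ and $\tilde v=tv$ with $t\in[0,1]$, and write $X(t,y)$ for $X(U)$. Let $\eta_1=\eta$ and $\eta_l=\eta^2$ for $l\ge2$. Define
\[
\Psi(t)=\max_{y>0}\Big\{2X(t,y)+(1-t)\,\delta\sum_{i,k}a_i^k\log q_i^k+\delta\sum_{i,l}\eta_l(\log y_i^l-y_i^l)\Big\}.
\]
The maximum is attained because $X\le0$ and the last sum is coercive. Fix a maximizer, and set
\[
\rho_i^k=\frac{(1-t)a_i^k}{q_i^k},\qquad\mu_i^l=\frac{\eta_l}{y_i^l},\qquad\nu_i^l=\mu_i^l-\eta_l,\qquad\nu_i^{K+1}=0 .
\]
By \eqref{dy}, the first-order conditions are
\begin{equation}\label{foc}
\sum_{k\ge l}(\bar x_i^k-\rho_i^k)=\nu_i^l\ge-\eta .
\end{equation}
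They imply $\mu_i^l\le K+1$ and $\eta_l\le\mu_i^l+\sum_{k\ge l}\rho_i^k\le(1+KL)/y_i^l$. Hence $K^{-14}\le y_i^l\le K^{14}$, and Proposition~\ref{prop_conc} applies.

We claim that $\rho_i$ is almost nondecreasing in $k$. Drop the index $i$. By \eqref{foc}, $\rho^k=\bar x^k-\nu^k+\nu^{k+1}$, so $\rho^k\le4K$ and $\rho^K\le1+\eta$. For $k<K$, monotonicity of $\bar x^k$ gives
\[
\rho^k-\rho^{k+1}\le2\mu^{k+1}+2\eta .
\]
On the other hand, $a^k\le a^{k+1}$ and $q^{k+1}\ge y^1\ge\eta/(K+1)$, so
\[
\rho^k-\rho^{k+1}\le\frac{\rho^ky^{k+1}}{q^{k+1}}\le\frac{CK^2\eta}{\mu^{k+1}} .
\]
The smaller of these two bounds is at most $CK\sqrt\eta=CK^{-2}$. Consequently $\rho^k\le1+C/K$, and the nondecreasing sequence $\hat\rho^k=\min(1,\max_{j\le k}\rho^j)$ satisfies
\begin{equation}\label{rhohat}
|\hat\rho^k-\rho^k|\le C/K,\qquad\rho^k\le(1+C/K)\hat\rho^k .
\end{equation}

By \eqref{foc} and \eqref{rhohat}, $\sum_{k\ge l}(\bar x_i^k-\hat\rho_i^k)\ge-C$ for all $i$ and $l$. Now
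\[
\sum_k\big(\xi(\bar x^k)-\xi(\hat\rho^k)\big)=\sum_{i,k}(\bar x_i^k-\hat\rho_i^k)\int_0^1\partial_i\xi\big(\lambda\bar x^k+(1-\lambda)\hat\rho^k\big)\,\dd\lambda .
\]
The integral lies in $[0,L]$ and is nondecreasing in $k$. By summation by parts, the right-hand side is at least $-CN$. Using \eqref{dvar}, \eqref{conc}, and \eqref{rhohat}, we find for almost every $t$ that
\begin{align*}
\Psi'(t)&=-\delta\sum_k\la\xi(x)\ra_k-\delta\sum_{i,k}a_i^k\log q_i^k\\
&\le\delta\sum_k\Big(\sum_ia_i^k\log\hat\rho_i^k-\xi(\hat\rho^k)\Big)-\delta\sum_{i,k}a_i^k\log\big((1-t)a_i^k\big)+CNK^{-1/2}.
\end{align*}
The quantity in the first parentheses is at most $B_\xi(\ba^k)$. Integrating in $t$ gives
\begin{equation}\label{integrated}
\Psi(1)\le\Psi(0)+\delta\sum_kB_\xi(\ba^k)+\delta\sum_{i,k}a_i^k(1-\log a_i^k)+CNK^{-1/2}.
\end{equation}

It remains to estimate the terms in \eqref{integrated}. The choice $y_i^l=\eta$ and \eqref{dy} give $\Psi(1)\ge2X^*-CN/K$. At $t=0$, we have $X(0,y)=\sum_i\phi_{h_i}(q_i)$ and $\log y-y\le0$. Replacing $q_i$ by $\max(q_i,\delta)$ lowers $\phi_{h_i}$ by at most $\delta/2$. Therefore
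\[
\Psi(0)\le\sum_i\sup_q\Big\{2\phi_{h_i}(q)+\int_0^1a_i\log q\Big\}+CN\delta\log(1/\delta).
\]
Since $B_\xi$ is convex and at least $-LN$, we have $\delta\sum_kB_\xi(\ba^k)\le\int_0^1B_\xi(\ba)+LN\delta$. Finally, $a_i$ is monotone and $a\mapsto a(1-\log a)$ has bounded variation on $[0,L]$. So $\delta\sum_ka_i^k(1-\log a_i^k)$ is within $C\delta$ of $\int_0^1a_i(1-\log a_i)$. Altogether, $2X^*\le\JJ(\ba)+CNK^{-1/2}$, and $\ba$ was arbitrary.
\end{proof}

\subsection{Free energy lower bound}
A general profile does not belong to a natural family indexed by $N$. For the cavity method, we instead keep each site with probability $t$ and rescale the variances so that each remaining site receives the same variance on average.

\begin{proposition}\label{prop_lower}
We have $2X^*\ge\JJ^*-CNK^{-1/(200P)}$.
\end{proposition}

\begin{proof}
Let $t_0=K^{-1/(20P)}$. For $t\in[t_0,1]$, let the $\tau_i$ in \eqref{Udef} have mean $t$, and take $\tilde v_e=t^{1-|e|}v_e$. Write $X(t,y)$ for $X(U)$, and define
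\[
\Psi(t)=\max_{y>0}\Big\{X(t,y)+\sum_{i,l}(\eta\log y_i^l-y_i^l)\Big\}.
\]
By \eqref{dy}, any maximizer has $\frac23\eta\le y_i^l\le\eta$, so Proposition~\ref{prop_conc} applies. Also $|\Psi(t)-X(t,0)|\le CN/K$. Fix $t<1$ and a maximizer $y$.

\medskip\noindent\emph{Step 1: removing a site.}
Let $X^\tau$ be the value of $X$ when $\tau$ is frozen. Turning on a site raises some variances from zero, so $X^\tau$ is nonincreasing in $\tau$ by \eqref{dvar}. Under $\Q$, the law of $\tau$ has density proportional to $\e^{\delta X^\tau}$. By Harris's inequality, it is stochastically dominated by the product Bernoulli$(t)$ law. The same holds for the other coordinates when one coordinate is frozen.

Fix a site $i$. Let $U^\circ$ be the Hamiltonian with $\tau_i$ frozen to $0$, with expectation $\la\cdot\ra^\circ$. Freezing $\tau_i$ to $1$ instead produces $U^\circ+W(1,y_i)$, where
\[
W(\lambda,\alpha)=\sum_{e\ni i}\Big(\sqrt{\lambda\tilde v_e}\,g_e\sigma_is_{e\setminus\{i\}}-\frac{\lambda\tilde v_e}2s_{e\setminus\{i\}}^2\Big)+\sum_l\Big(\sqrt{\alpha^l}\,z_i^l\sigma_i-\frac{\alpha^l}2\Big).
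\]
The normal variables in this sum do not appear in $U^\circ$. So under $\la\cdot\ra^\circ$, given all other variables, $W(\lambda,\alpha)$ is normal with mean $-\Sigma/2$ and variance
\[
\Sigma=\lambda\,\partial_i\xi(\tau/t)+\|\alpha\|_1 .
\]
By stochastic domination, $\la\partial_i\xi(\tau/t)\ra^\circ\le L$. Hence \eqref{dvar} and \eqref{jensen} show that
\[
D_i=X\big(U^\circ+W(1,y_i)\big)-X(U^\circ)\in[-C,0].
\]
It follows that
\begin{equation}\label{Qtau}
\Q(\tau_i=1)=\frac{t\e^{\delta D_i}}{1-t+t\e^{\delta D_i}}\in\big[t(1-C\delta),\,t\big].
\end{equation}
Conditioned on $\tau_i=1$, the two-replica laws for $U$ become those for $U^\circ+W(1,y_i)$.

By \eqref{Qtau}, $\rho^k=\bar x^k/t$ belongs to $[0,1]^N$. Let $r^k=\nabla\xi(\rho^k)$ and $r^0=0$. Then $\rho_i$ and $r_i$ are paths, and $r_i\le L$. Put $\theta(x)=x\cdot\nabla\xi(x)-\xi(x)=\sum_p(p-1)\xi_p(x)$. We differentiate $X$ through the law of $\tau$ and through $\tilde v$, and then apply \eqref{conc} to each $\xi_p$:
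\begin{equation}\label{dt}
\begin{split}
\partial_tX&=\sum_i\frac{\e^{\delta D_i}-1}{\delta(1-t+t\e^{\delta D_i})}+\frac\delta2\sum_k\la\theta(x/t)\ra_k\\
&\ge\sum_iD_i+\frac\delta2\sum_k\theta(\rho^k)-CNK^{-1/4}.
\end{split}
\end{equation}
Also define
\[
\Delta_i=\delta\sum_k\big\la|\partial_i\xi(x/t)-r_i^k|\big\ra_k,\qquad E_i=t^{-P}\Delta_i^{1/4}.
\]
By \eqref{conc}, $\sum_i\Delta_i\le CNt^{-P}K^{-1/2}$. Since $t\ge t_0$, Jensen's inequality gives
\begin{equation}\label{Eavg}
\frac1N\sum_iE_i\le CK^{-1/16}.
\end{equation}

\medskip\noindent\emph{Step 2: identifying the cavity field.}
Call $i$ \emph{good} if $\sum_j(\partial_i\partial_j\xi(\one))^2\le t^{2P}$. By \eqref{H2}, at most $\eps t^{-2P}N\le N/K$ sites are not good. Fix a good site $i$. Changing $\tau_j$ alters $\partial_i\xi(\tau/t)$ by at most $t^{-P}\partial_i\partial_j\xi(\one)$. Stochastic domination and the bounded differences inequality therefore give
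\begin{equation}\label{expmom}
\big\la\e^{8|W(\lambda,\alpha)|}\big\ra^\circ\le2\big\la\e^{36\Sigma}\big\ra^\circ\le C\qquad\text{for }\lambda\in[0,1],\ \|\alpha\|_1\le L+1 .
\end{equation}
For $\lambda\in[0,1]$ and $\alpha\in[0,\infty)^K$ with $\|\alpha\|_1\le1$, consider the Hamiltonian
\[
U^{\lambda,\alpha}=U^\circ+W\Big(\lambda,\ \big(\alpha^l+(1-\lambda)(r_i^l-r_i^{l-1})\big)_{l=1}^K\Big).
\]
Let $\la\cdot\ra_k^{\lambda,\alpha}$ be its two-replica expectation, and set
\[
f(\lambda,\alpha)=X(U^{\lambda,\alpha})-X(U^\circ),\qquad\pi^k(\lambda,\alpha)=\la\sigma_i\sigma_i'\ra_k^{\lambda,\alpha}.
\]
At $\lambda=1$ we have $f(1,y_i)=D_i$, and $|\pi^k(1,y_i)-\rho_i^k|\le C\delta$ by \eqref{Qtau}. At $\lambda=0$ site $i$ decouples, so $f(0,\alpha)$ is the value of $\phi_{h_i}$ at the path $r_i^k+\sum_{l\le k}\alpha^l$. Comparing \eqref{dphi} with \eqref{dvar} shows that $\pi^k(0,0)$ is the value of $T_i=T_{h_i}(r_i)$ on $[m_k,m_{k+1})$. In between, \eqref{dvar} gives
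\[
\partial_\lambda f=-\frac\delta2\sum_k\big\la\sigma_i\sigma_i'\big(\partial_i\xi(x/t)-r_i^k\big)\big\ra_k^{\lambda,\alpha}.
\]

Let $\varphi$ be any function of two replicas with values in $[0,1]$ that does not involve $\tau_i$. By \eqref{densbound}, \eqref{expmom}, Cauchy--Schwarz, and \eqref{Qtau},
\[
\la\varphi\ra_k^{\lambda,\alpha}\le C\big(\la\varphi\ra_k^\circ\big)^{1/2}\le C\big(\la\varphi\ra_k^{1,y_i}\big)^{1/4}\le C\big(\la\varphi\ra_k/t\big)^{1/4}.
\]
Apply this with $\varphi=t^P|\partial_i\xi(x/t)-r_i^k|/(2L)$, and use Jensen's inequality in $k$. We obtain $|\partial_\lambda f|\le CE_i$, and so
\begin{equation}\label{cav}
|f(1,\alpha)-f(0,\alpha)|\le CE_i .
\end{equation}
Since $\|y_i\|_1\le K^{-5}$, the choice $\alpha=y_i$ yields
\begin{equation}\label{cav1}
|D_i-\phi_{h_i}(r_i)|\le C(E_i+1/K).
\end{equation}

Next we compare derivatives in $\alpha$. The effect of $\alpha$ on the law of $(\sigma_i,\sigma_i')$ is the same as that of adding $W'=\sum_l(\sqrt{\alpha^l}\,\tilde z^l\sigma_i-\alpha^l/2)$ to $U^{\lambda,0}$, where $\tilde z^l$ is a new normal variable at level $l$. As $\log\la\e^{|W'|}\ra\le C\|\alpha\|_1^{1/2}$, the second bound in \eqref{densbound} gives
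\begin{equation}\label{holder}
|\pi^k(\lambda,\alpha)-\pi^k(\lambda,0)|\le C\|\alpha\|_1^{1/2}.
\end{equation}
Let $\alpha$ have the single nonzero entry $\alpha^l=\kappa\in(0,1]$. By \eqref{dvar} and \eqref{holder},
\[
\Big|f(\lambda,\alpha)-f(\lambda,0)+\frac{\kappa\delta}2\sum_{k\ge l}\pi^k(\lambda,0)\Big|\le C\kappa^{3/2}.
\]
Use this at $\lambda=0$ and $\lambda=1$, apply \eqref{cav}, and optimize over $\kappa$. The result is
\[
\Big|\delta\sum_{k\ge l}\big(\pi^k(1,0)-\pi^k(0,0)\big)\Big|\le CE_i^{1/3},
\]
which is trivial if $E_i\ge1$. By \eqref{holder} with $\alpha=y_i$, we also have $|\pi^k(1,0)-\rho_i^k|\le C/K$. Hence
\[
\sup_u\Big|\int_u^1(\rho_i-T_i)\Big|\le C(E_i^{1/3}+1/K).
\]
Both $\rho_i$ and $T_i$ are nondecreasing with values in $[0,1]$. Each is therefore within $1/n$ in $L^1$ of the step function given by its averages over $n$ equal intervals. So $\|\rho_i-T_i\|_{L^1}\le2/n+Cn(E_i^{1/3}+1/K)$ for every $n$, and optimizing gives
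\begin{equation}\label{cav2}
\|\rho_i-T_i\|_{L^1}\le C(E_i^{1/6}+K^{-1/2}).
\end{equation}
At sites that are not good, the left-hand sides of \eqref{cav1} and \eqref{cav2} are at most $C$. By \eqref{Eavg},
\begin{equation}\label{cavsum}
\sum_i\Big(|D_i-\phi_{h_i}(r_i)|+\|\rho_i-T_i\|_{L^1}\Big)\le CNK^{-1/96}.
\end{equation}

\medskip\noindent\emph{Step 3: a trial point for $\JJ$.}
The paths $a_i=r_iT_i$ take values in $[0,L]$. The function $z\mapsto z(1-\log z)$ is $\frac12$-H\"older on $[0,1]$. So \eqref{Aexact} and \eqref{cavsum} give
\begin{equation}\label{Abound}
\sum_iA_{h_i}(a_i)\le2\sum_iD_i+\delta\sum_{i,k}r_i^k\rho_i^k(1-\log\rho_i^k)+CNK^{-1/192}.
\end{equation}
Fix $k$, and abbreviate $\rho=\rho^k$ and $b_i=r_i^k\rho_i^k=\sum_{e\ni i}v_e\rho_e$. When $\rho_e>0$, we have $x_e\ge\rho_e\big(1+\sum_{i\in e}\log(x_i/\rho_i)\big)$ for all $x\in(0,1]^N$. Summing over $e$ gives
\[
\sum_ib_i\log x_i-\xi(x)\le\sum_ib_i\log\rho_i-\xi(\rho).
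\]
In the supremum defining $B_\xi$, replacing each $x_i$ by $\max(x_i,1/K)$ loses at most $LN/K$. Hence, for $u\in[m_k,m_{k+1})$,
\[
B_\xi(\ba(u))\le\sum_ib_i\log\rho_i-\xi(\rho)+\|\ba(u)-\boldsymbol b\|_1\log K+LN/K .
\]
On $[0,\delta)$ we have $\ba=0$, and $B_\xi(0)=0$. Now integrate over $u$ and add \eqref{Abound}. The terms $b_i\log\rho_i$ cancel, and $\sum_ib_i-\xi(\rho)=\theta(\rho)$. By \eqref{cavsum} and \eqref{dt},
\[
\JJ^*\le\JJ(\ba)\le2\sum_iD_i+\delta\sum_k\theta(\rho^k)+CNK^{-1/192}\le2\,\partial_tX+CNK^{-1/192}.
\]
Thus $2\Psi'(t)\ge\JJ^*-CNK^{-1/192}$ for almost every $t\in[t_0,1]$. By Jensen's inequality, $X(t_0,0)\ge\E U=-t_0\xi(\one)/2$. Integrating in $t$ and using $\JJ^*\le0$, we conclude that
\[
2X^*=2X(1,0)\ge\JJ^*-CN(t_0+K^{-1/192}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Combine Propositions~\ref{prop_upper} and~\ref{prop_lower} with \eqref{XvsF}, \eqref{Vdef}, and \eqref{params}.
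\end{proof}

\subsection{Reduction to a single species}
We use two standard estimates. First, suppose two Gaussian Hamiltonians have the same mean and their covariances differ by at most $\gamma N$ everywhere. By Gaussian interpolation (see \cite[Proposition~3.1]{BS}), their free energies differ by at most $\gamma$. Second, for any Hamiltonian $H$ on $\{-1,1\}^N$ and any $\alpha>0$,
\begin{equation}\label{zerotemp}
0\le\frac1N\max_\sigma H(\sigma)-\frac1{\alpha N}\log\Big(2^{-N}\sum_\sigma\e^{\alpha H(\sigma)}\Big)\le\frac{\log2}\alpha .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm_bal}]
We may assume $\eps\le1/2$. Let $B^\single(b)=\sup_{x\in[0,1]}\{b\log x-\xi^\single(x)\}$, and define
\[
\VV^\single=\log\cosh h+\frac{\xi^\single(1)}2+\frac12\inf_{a\le L}\Big\{A_h(a)+\int_0^1B^\single(a(u))\,\dd u\Big\}.
\]
We compare $\xi$ with $\xi^\single$ from both sides.

The first comparison is the key inequality of \cite{BS}. Since $x_e\le|e|^{-1}\sum_{i\in e}x_i^{|e|}$ on $[0,1]^N$, assumption \eqref{H3} gives $\xi(x)\le\sum_i\xi^\single(x_i)+\eps N$. Therefore
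\begin{equation}\label{Blower}
B_\xi(\boldsymbol b)\ge\sum_iB^\single(b_i)-\eps N .
\end{equation}

For the second comparison, let $x\in[\eps,1]^N$ have geometric mean $\check x$. We have $x_e\ge\check x^{|e|}\big(1+\sum_{i\in e}\log(x_i/\check x)\big)$ and $\sum_i\log(x_i/\check x)=0$. By \eqref{H3},
\[
\xi(x)\ge\sum_p\check x^p\sum_id_{p,i}\Big(\frac1p+\log\frac{x_i}{\check x}\Big)\ge N\xi^\single(\check x)-\eps N\big(1+\log(1/\eps)\big).
\]
Restricting the supremum in $B_\xi$ to $[\eps,1]^N$ loses at most $L\eps N$. Hence, for every $b\ge0$,
\begin{equation}\label{Bupper}
B_\xi(b\one)\le NB^\single(b)+CN\sqrt\eps .
\end{equation}

Apply \eqref{Blower} to an arbitrary $\ba$, and \eqref{Bupper} to $\ba=(a,\dots,a)$. Since $|\xi(\one)-N\xi^\single(1)|\le\eps N$, we get $|\VV(\xi,h\one)-\VV^\single|\le C\sqrt\eps$. Theorem~\ref{thm_main} then gives
\begin{equation}\label{almost}
|F(\xi,h\one)-\VV^\single|\le C\eps^c .
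\end{equation}

To identify $\VV^\single$, consider the profile $v_e=N\beta_p^2/\binom Np$ for $|e|=p$. It satisfies \eqref{H1}--\eqref{H3} with $\eps=O(1/N)$. Its covariance differs from that of the single-species model by $O(1)$. Letting $N\to\infty$ in \eqref{almost} shows that $\VV^\single=\PP(\bbeta,h)$.

For the ground state energy, apply the free energy statement to $(\alpha^2\xi,\alpha h)$. Then use \eqref{zerotemp} for both models and let $\alpha\to\infty$.
\end{proof}

\section{Proofs of applications}\label{sec_app_proofs}

\subsection{Multi-species models}

\begin{proof}[Proof of Corollary~\ref{cor_BS}]
For large $N$, the proportion of each species $s$ is at most $R\lambda_s$. So the terms of order $p>P$ contribute at most $N\sum_{p>P}R^p\beta_p^2$ to the covariance, and the same bound holds in the single-species model. By interpolation, we may assume that only orders $p\le P$ appear.

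Deleting the terms with a repeated index changes the covariance by $O(1)$. What remains has the law of the model with profile
\[
v_{\{i_1,\dots,i_p\}}=p!\,N^{1-p}\Delta^2_{s(i_1),\dots,s(i_p)} .
\]
For this profile, $\partial_i\partial_j\xi(\one)=O(1/N)$, and \eqref{BSbal} gives $d_{p,i}\to p\beta_p^2$ uniformly in $i$. So \eqref{H1}--\eqref{H3} hold with $L$ fixed and $\eps\to0$. Theorem~\ref{thm_bal} gives convergence of the free energy. Since this holds for every multiple of $H_N$, convergence of the ground state energy follows from \eqref{zerotemp}.
\end{proof}

\subsection{Regular hypergraphs}

\begin{proof}[Proof of Corollary~\ref{cor_hyper}]
In the Gaussian case, $v_e=p\beta^2/d$ for $e\in G$, so $d_{p,i}=p\beta^2$ for every $i$. Moreover,
\[
\partial_i\partial_j\xi(\one)\le p\beta^2d'/d,\qquad\sum_j\partial_i\partial_j\xi(\one)=p(p-1)\beta^2 .
\]
Thus Theorem~\ref{thm_bal} applies with $P=p$ and $\eps=p^3\beta^4d'/d$.

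For random signs we use Lindeberg's replacement argument, as in \cite{CH}. The third derivative of the log-partition function in $J_e$ is $O(v_e^{3/2})$, and the first two moments of the two coupling laws agree. So changing the law alters the free energy by $O(N^{-1}\sum_ev_e^{3/2})=O(d^{-1/2})$. In both cases, the statement about the ground state energy follows from \eqref{zerotemp}.
\end{proof}

\subsection{Necessity of the mean-field condition}

\begin{proof}[Proof of Corollary~\ref{cor_sharp}]
Here $v_{\{i,j\}}=2\beta^2(S_N)_{ij}$, so $d_{2,i}=2\beta^2$, and the left-hand side of \eqref{H2} equals $4\beta^4N^{-1}\tr S_N^2$. Theorem~\ref{thm_bal} shows that (a) implies (b), and (b) trivially implies (c).

Now let $\beta<1/\sqrt2$, so that $\PP(\bbeta,0)=\beta^2/2$ by \cite{ALR}. With $J_e=\sqrt{v_e}\,g_e$, the partition function at zero field equals
\[
\prod_e\cosh J_e\cdot2^{-N}\sum_\sigma\prod_e(1+\sigma_e\tanh J_e).
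\]
The second factor has mean one, so Jensen's inequality gives $NF(\xi_N,0)\le\sum_e\E\log\cosh J_e$. For $v\le1$, we have $\E\log\cosh(\sqrt v\,g)\le v/2-c_0v^2/2$ with $c_0>0$ absolute. Since $\sum_ev_e=N\beta^2$ and $\sum_ev_e^2=2\beta^4\tr S_N^2$, this proves the final assertion. That assertion shows that (c) implies (a).
\end{proof}

\end{document}
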